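\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem \ref{thm_class}}
\newtheorem*{theoremB}{Theorem \ref{thm_exist}}
\newtheorem*{theoremC}{Theorem \ref{thm_energy}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Span}{span}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Willmore two-spheres]{Willmore two-spheres in spheres of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Willmore immersions of the two-sphere into $\Sp^n$ for every $n$. Such an immersion is the twistor projection of a rational curve, or it comes from a Euclidean minimal surface with rational Weierstrass data by at most $(n-3)/2$ adjoint transforms. Every type allowed by this bound occurs. The proof rests on a sequence of holomorphic differentials. We also show that the Willmore energy is always a multiple of $4\pi$.
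\end{abstract}

\subjclass[2020]{53A31, 53C42, 53C43}
\keywords{Willmore spheres, holomorphic differentials, adjoint transforms}

\maketitle

\section{Introduction}

Holomorphic differentials are the classical tool for finding the two-spheres that solve a geometric variational problem. We apply them here to Willmore surfaces in $\Sp^n$, the critical points of the conformally invariant energy $\mathcal W=\int(1+|\vec H|^2)\,dA$, with no restriction on the codimension.

R.~Bryant \cite{B} proved that the Willmore two-spheres in $\Sp^3$ come from minimal surfaces in $\R^3$. N.~Ejiri \cite{E}, E.~Musso \cite{Mu} and S.~Montiel \cite{Mo} settled the case of $\Sp^4$, where twistor curves also appear, and Ejiri treated in all dimensions the spheres that have a dual surface. In higher codimension there may be no dual surface. X.~Ma \cite{M} introduced adjoint transforms as a substitute, and X.~Ma, C.~Wang and P.~Wang \cite{MWW} used them to obtain the classification in $\Sp^5$. J.~Dorfmeister and P.~Wang \cite{DW} studied the problem with loop groups, and P.~Wang \cite{W} gave a coarse classification of the corresponding potentials. To the best of our knowledge, a geometric classification has been missing for every $n\geq6$.

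We obtain it for all $n$. The terms used in the statement are defined in Section \ref{s2}.

\begin{theoremA}
Let $y:\Sp^2\to\Sp^n$ be a Willmore immersion. Then one of the following holds:
\begin{enumerate}
\item $y$ is totally isotropic, lies in a round subsphere of even dimension, and is the twistor projection of a rational curve of rank two; or
\item $y$ has finite isotropy order $k$, and there is a unique finite sequence of Willmore surfaces $y=y_0,y_1,\dots,y_m$ such that $y_{j+1}$ is an adjoint transform of $y_j$, the isotropy order of $y_j$ is $k+j$, and $y_m$ is, after a stereographic projection, a minimal surface $F+\bar F$ in $\R^n$, with $F$ a rational null curve in $\C^n$. Moreover, $2(k+m)+3\leq n$.
\end{enumerate}
\end{theoremA}

In the second case we say that $y$ has \emph{type} $(k,m)$. For $n\leq4$ the only type is $(0,0)$, and for $n=5$ we recover the classes of \cite{MWW}. Both constructions can be reversed. In particular, a sphere of type $(k,m)$ is computed, without integration, from $F$ and $m$ rational functions (Proposition \ref{p_data}). The list of types is sharp.

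\begin{theoremB}
For all integers $k,m\geq0$ with $2(k+m)+3\leq n$ there is a Willmore immersion $\Sp^2\to\Sp^n$ of type $(k,m)$.
\end{theoremB}

The same tools extend to all dimensions the quantization of the energy known for $n\leq4$ from \cite{B,Mo}.

\begin{theoremC}
The Willmore energy of a Willmore immersion $\Sp^2\to\Sp^n$ is an integer multiple of $4\pi$.
\end{theoremC}

Our use of holomorphic differentials is in the spirit of the work of D.~Fetcu and H.~Rosenberg \cite{FR} on surfaces with parallel mean curvature in Sasakian space forms. They work with a connection adapted to the geometry, produce holomorphic differentials that must vanish on spheres, and reduce the codimension by means of a parallel normal subbundle. Here the adapted connection is the one that makes the mean curvature sphere parallel. The idea of following adjoint transforms until a minimal surface appears comes from \cite{MWW} (see also \cite{LP} for $\Sp^4$). Its difficulty is that the transforms have singular points, where their differentials could have poles. We avoid this by using the topology of $\Sp^2$ only once, on the original immersion. The vanishing of our differentials says that a formal resolvent is polynomial in a parameter. This property is local, and it passes to every adjoint transform regardless of singularities. It is a form of K.~Uhlenbeck's finiteness theorem \cite{U}, close to the criterion of A.~Aleman, R.~Pacheco and J.~C.~Wood \cite{APW}. Part (1) of Theorem \ref{thm_class} is close to Ejiri's twistor construction \cite{E}; the main new statement is part (2).

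Section \ref{s2} collects the structure equations and the definitions. The differentials are introduced in Section \ref{s3}, and Theorem \ref{thm_class} is proved in Section \ref{s4}. Section \ref{s5} contains the converse construction and the proofs of Theorems \ref{thm_exist} and \ref{thm_energy}.

\section{Preliminaries}\label{s2}

We regard $\Sp^n$ as the set of null lines of $\R^{n+1,1}$. The metric is extended bilinearly to $\C^{n+2}$, and all vector bundles are complexified. Let $y$ be a conformal immersion of a Riemann surface into $\Sp^n$, let $z$ be a local coordinate, $\partial=\partial/\partial z$, and let $Y$ be a lift of $y$ to the light cone with $\ip{Y_z}{Y_{\bar z}}=1/2$. The \emph{mean curvature sphere}
$$
V=\Span\{Y,Y_z,Y_{\bar z},Y_{z\bar z}\}
$$
has signature $(3,1)$, so $V^\perp$ is positive definite. Let $N$ be the real section of $V$ with $\ip NN=\ip N{Y_z}=0$ and $\ip NY=-1$. Denote by $D$ and $\bar D$ the covariant derivatives in $V^\perp$ along $z$ and $\bar z$. We recall from \cite{BPP} that there are a function $s$ and a section $\kappa$ of $V^\perp$ such that
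\begin{equation}\label{structure}
\begin{aligned}
Y_{zz}&=-\tfrac s2Y+\kappa,\qquad Y_{z\bar z}=-\ip\kappa{\bar\kappa}Y+\tfrac12N,\\
N_z&=-2\ip\kappa{\bar\kappa}Y_z-sY_{\bar z}+2\bar D\kappa,\\
\psi_z&=D\psi+2\ip\psi{\bar D\kappa}Y-2\ip\psi\kappa Y_{\bar z},
\end{aligned}
\end{equation}
for all sections $\psi$ of $V^\perp$. The Ricci equation is
\begin{equation}\label{Ricci}
\bar DD\psi-D\bar D\psi=2\ip\psi\kappa\bar\kappa-2\ip\psi{\bar\kappa}\kappa,
\end{equation}
and the Codazzi equation says that $\bar D\bar D\kappa+\frac{\bar s}2\kappa$ is real. The immersion is Willmore if and only if
\begin{equation}\label{Willmore}
\bar D\bar D\kappa+\tfrac{\bar s}2\kappa=0,
\end{equation}
and then it is real analytic. We also have $2i\ip\kappa{\bar\kappa}\,dz\wedge d\bar z=(1+|\vec H|^2-K)\,dA$, where $K$ is the Gaussian curvature.

\begin{definition}
The \emph{isotropy order} $k(y)$ is the supremum of the integers $k\geq 0$ such that $\ip{\partial^jY}{\partial^jY}\equiv0$ for all $j\leq k+1$. If $k(y)=\infty$, then $y$ is \emph{totally isotropic}.
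\end{definition}

Equivalently, $Y,\dots,\partial^{k+1}Y$ span an isotropic subspace, so the order depends neither on the lift nor on the coordinate. If $k=k(y)$ is finite, then $\ip{\partial^iY}{\partial^jY}$ vanishes for $i+j<2k+4$ and does not vanish for $i+j=2k+4$. The Gram matrix of $Y,\dots,\partial^{2k+4}Y$ is then non-singular, whence
\begin{equation}\label{bound}
2k(y)+3\leq n.
\end{equation}

Write $\R^{n+1,1}=\R o\oplus\R^n\oplus\R q$, with $o$ and $q$ null and $\ip oq=-1$. For $a\in\C^n$ define an isometry $T_a$ by
$$
T_aq=q,\qquad T_ae=e+\ip eaq\quad(e\in\C^n),\qquad T_ao=o+a+\tfrac12\ip aaq.
$$
Then $T_aT_b=T_{a+b}$, and $x\mapsto[T_xo]$ is the inverse of the stereographic projection from $q$. If $x$ is a map into $\C^n$ and $X=T_xo$, then $\partial^jX\in T_x(\partial^jx+\C q)$ for $j\geq1$, so
\begin{equation}\label{Euclid}
\ip{\partial^jX}{\partial^jX}=\ip{\partial^jx}{\partial^jx}.
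\end{equation}
Also $X_{z\bar z}=T_x(x_{z\bar z}+\ip{x_z}{x_{\bar z}}q)$. Hence a conformal immersion $x$ into $\R^n$ is minimal if and only if $q\in V$. A \emph{null curve} is a non-constant meromorphic map $F$ into $\C^n$ with $\ip{F'}{F'}=0$.

From now on the domain is $\Sp^2=\C\cup\{\infty\}$. To allow singular points, we work over the field $\F$ of functions on $\Sp^2$ that are locally quotients of complex-valued real analytic functions. It contains $\F_0=\C(z,\bar z)$.

\begin{lemma}\label{l_field}
Let $g\in\F$.
\begin{enumerate}
\item If $g_{\bar z}=0$, then $g\in\C(z)$.
\item If $g_z\in\C(z)$, then $g_z$ has a primitive in $\C(z)$.
\item A subspace of $\F^{n+2}$ that is stable under $\bar\partial$ has a basis in $\C(z)^{n+2}$. If it is also stable under $\partial$, then it is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally $g=a(z,\bar z)/b(z,\bar z)$. Replace $\bar z$ by an independent variable $w$ and fix $w_0$ with $b(\cdot,w_0)\not\equiv0$. In case (1), $g$ equals the meromorphic function $g(\cdot,w_0)$. In case (2), this function is a local primitive of $g_z$, so $g_z$ has no residues. For (3), take the reduced echelon basis. The derivative of a basis vector lies in the subspace and has zero pivot entries, so it vanishes.
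\end{proof}

By a \emph{surface} we mean a non-constant, conformal, real null line $y\subset\F^{n+2}$. It is an analytic conformal immersion on an open dense subset of $\Sp^2$. The vectors $Y$, $N$, $\kappa$ and their derivatives are products of elements of $\F^{n+2}$ with one fixed square root of an element of $\F$. Thus their spans and their inner products are defined over $\F$, and identities between them can be checked near a generic point.

Let $B\subset\F^{n+2}$ be a real non-degenerate subspace. Write $\partial=\nabla+A$ and $\bar\partial=\bar\nabla+\bar A$, where $\nabla,\bar\nabla$ preserve $B$ and $B^\perp$, while $A,\bar A$ interchange them. The metric connections
$$
d_B^\lambda=(\nabla+\lambda^{-1}A)\,dz+(\bar\nabla+\lambda\bar A)\,d\bar z,\qquad\lambda\in\C^*,
$$
are all flat if and only if $[\bar\nabla,A]=0$. For $B=V$ this condition is \eqref{Willmore}, by \eqref{structure}.

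\begin{definition}
The subspace $B$ is \emph{polynomial} if $d_B^\lambda=\Phi^{-1}\circ d\circ\Phi$ for some $\Phi\in GL_{n+2}(\F[\lambda,\lambda^{-1}])$. A surface is polynomial if its mean curvature sphere is. Such a surface is Willmore.
\end{definition}

Next we recall the transforms of \cite{M}. Every real null line $\hat y\neq y$ of $V$ is spanned by
$$
\hat Y=N+\bar\mu Y_z+\mu Y_{\bar z}+\tfrac12|\mu|^2Y
$$
for a unique $\mu\in\F$. Set
$$
p=Y_z+\tfrac\mu2Y,\quad\eta=\bar D\kappa+\tfrac{\bar\mu}2\kappa,\quad\rho=\bar\mu_z-2\ip\kappa{\bar\kappa},\quad\theta=\mu_z-\tfrac12\mu^2-s.
$$
The vectors $p,\bar p$ span the orthogonal complement of $E=y\oplus\hat y$ in $V$, with $\ip pp=0$ and $\ip p{\bar p}=1/2$. Equations \eqref{structure} become
\begin{equation}\label{pair}
\begin{aligned}
Y_z&=-\tfrac\mu2Y+p,&\hat Y_z&=\tfrac\mu2\hat Y+\rho p+\theta\bar p+2\eta,\\
p_z&=\tfrac\mu2p+\tfrac\theta2Y+\kappa,&\bar p_z&=-\tfrac\mu2\bar p+\tfrac12(\rho Y+\hat Y),\\
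\psi_z&=D\psi+2\ip\psi\eta Y-2\ip\psi\kappa\bar p.
\end{aligned}
\end{equation}
The $E^\perp$-components of $Y_z$ and $\hat Y_z$ are $p$ and $\hat p=\rho p+\theta\bar p+2\eta$.

\begin{definition}
The line $\hat y\subset V$ is an \emph{adjoint transform} of $y$ if $\ip p{\hat p}=\ip{\hat p}{\hat p}=0$ or, equivalently, if $\theta=0$ and $\ip\eta\eta=0$. It is allowed to be constant.
\end{definition}

Finally, let $n=2t$. If $W\subset\C^{2t+2}$ is an isotropic subspace of dimension $t+1$, then $W\cap\bar W$ is a real null line, the \emph{twistor projection} of $W$. For a rational curve $W(z)$ of such subspaces, $\omega(a,b)=\ip{a_z}b$ is a skew-symmetric form on $W$. The curve has \emph{rank two} if $\omega$ has rank two at a generic point.

\section{Holomorphic differentials}\label{s3}

\subsection{The differentials of a Willmore sphere}
We use formal series $\sum_{i\leq i_0}C_i\partial^i$ with matrix coefficients, multiplied according to the rule
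$$
\partial^{-1}\circ C=\sum_{i\geq0}(-1)^i(\partial^iC)\,\partial^{-i-1}.
$$
If $C_{i_0}\neq0$, we call $i_0$ the \emph{order} and $C_{i_0}$ the \emph{leading coefficient}. Given $B$, the operator $\nabla=\partial-A$ is invertible, and
\begin{equation}\label{resolvent}
G=(\nabla+\lambda^{-1}A)^{-1}=\sum_{j\geq0}\lambda^{-j}G_j,\qquad G_j=(-\nabla^{-1}A)^j\nabla^{-1}.
\end{equation}
The order of $G_j$ is at most $-j-1$. If $d_B^\lambda=\Phi^{-1}\circ d\circ\Phi$, then also
\begin{equation}\label{resolvent2}
G=\Phi^{-1}\partial^{-1}\Phi=\sum_{i\geq0}(-1)^i\Phi^{-1}(\partial^i\Phi)\,\partial^{-i-1}.
\end{equation}
In particular, if $B$ is polynomial, then $G_j=0$ for all large $j$.

\begin{proposition}\label{p_hol}
Let $y:\Sp^2\to\Sp^n$ be a Willmore immersion and $B=V$. If $G_j$ has order $-r-1$ and leading coefficient $\Theta_j$, then $\Theta_j\,dz^r$ is a holomorphic differential on $\Sp^2$ with values in the endomorphisms of the holomorphic bundle $(\Sp^2\times\C^{n+2},\bar\nabla)$. Consequently, $G_j=0$ for all large $j$.
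\end{proposition}

\begin{proof}
In another coordinate $\tilde z$ we have $\nabla=\tilde z'\tilde\nabla$ and $A=\tilde z'\tilde A$, so $G_j=\tilde G_j\circ(\tilde z')^{-1}$. Therefore $r$ does not depend on the chart and $\Theta_j=(\tilde z')^r\tilde\Theta_j$.

Since $d_V^\lambda$ is flat, $\bar\nabla+\lambda\bar A$ commutes with $G$. The coefficient of $\lambda^{-j}$ gives
$$
[\bar\nabla,G_j]+[\bar A,G_{j+1}]=0.
$$
The order of $G_{j+1}=-\nabla^{-1}AG_j$ is at most $-r-2$, so $[\bar\nabla,\Theta_j]=0$.

A holomorphic bundle on $\Sp^2$ is a sum of line bundles. Its product with the $r$-th power of the canonical bundle thus has no non-zero holomorphic sections when $r$ is large. As $r\geq j$, the last assertion follows.
\end{proof}

\begin{proposition}\label{p_poly}
A Willmore immersion $y:\Sp^2\to\Sp^n$ is polynomial. One can take $\Phi$ orthogonal, analytic on all of $\Sp^2$, and equal to the identity at a given point $z_0$.
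\end{proposition}

\begin{proof}
Since $\Sp^2$ is simply connected, there is a unique $\Phi$ with $d_V^\lambda=\Phi^{-1}\circ d\circ\Phi$ and $\Phi(z_0)=\mathrm{Id}$. It is orthogonal, analytic on $\Sp^2$, holomorphic in $\lambda\in\C^*$, and real for $|\lambda|=1$. Write $\Phi=\sum_j\lambda^j\Phi_j$.

By Proposition \ref{p_hol} and \eqref{resolvent2}, there is $j_0$ such that no $\Phi^{-1}\partial^i\Phi$ contains a power of $\lambda$ below $-j_0$. Since $\Phi^{-1}\bar\partial\Phi=(\lambda-1)\bar A$, the same holds for every $\Phi^{-1}\bar\partial^l\partial^i\Phi$. So, for $j<-j_0$, the coefficient $\Phi_j$ vanishes to infinite order at $z_0$, and hence everywhere. By reality $\Phi_j=0$ for $j>j_0$ as well. The inverse of $\Phi$ is its adjoint, so it is also a Laurent polynomial.
\end{proof}

\subsection{The first non-zero inner products}
The next lemma is a local version of the nilpotency of the first return map in \cite{BW}. For two pairs of local sections $u_1,u_2$ of $B$ and $\xi_1,\xi_2$ of $B^\perp$, define $2\times2$ matrices of operators by
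$$
M_{ab}=\sum_{i\geq0}(-1)^i\ip{u_a}{\nabla^iu_b}\,\partial^{-i-1},\qquad S_{ab}=\sum_{i\geq0}(-1)^i\ip{\xi_a}{\nabla^i\xi_b}\,\partial^{-i-1}.
$$

\begin{lemma}\label{l_return}
Let $B$ be polynomial. Assume that
$$
A=\sum_{a,b}c_{ab}\big(\ip{u_b}{\cdot}\,\xi_a-\ip{\xi_a}{\cdot}\,u_b\big)
$$
for a constant invertible matrix $c$, and that the leading coefficient $M_0$ of $M$ is invertible. Then either all the products $\ip{\nabla^i\xi_a}{\nabla^j\xi_b}$ vanish, or there is $l\geq0$ with the following properties: these products vanish for $i+j<2l$, the matrix $h_{ab}=\ip{\nabla^l\xi_a}{\nabla^l\xi_b}$ has rank one, and $M_0c^Thc$ is nilpotent.
\end{lemma}

\begin{proof}
For any section $\zeta$ we have $\nabla^{-1}\circ\zeta=\sum_i(-1)^i(\nabla^i\zeta)\partial^{-i-1}$. As $\nabla$ preserves $B$ and $B^\perp$, it follows from \eqref{resolvent} that
$$
\big(\ip{u_a}{G_{2j}\circ u_b}\big)_{a,b}=(-Mc^TSc)^jM.
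$$
This vanishes for large $j$.

Suppose that some product is non-zero, and let $r$ be the least value of $i+j$ for which this happens. Differentiating the products of total order $r-1$, we get
$$
\ip{\nabla^i\xi_a}{\nabla^{r-i}\xi_b}=(-1)^i\ip{\xi_a}{\nabla^r\xi_b}.
$$
So $S$ has order $-r-1$, and its leading coefficient satisfies $S_0^T=(-1)^rS_0$. The top coefficient of $(-Mc^TSc)^jM$ shows that $M_0c^TS_0c$ is nilpotent, hence $\det S_0=0$. A non-zero skew-symmetric $2\times2$ matrix is invertible. Therefore $r=2l$ is even and $h=(-1)^lS_0$ has rank one.
\end{proof}

For a surface $y$, put $\xi_1=\kappa$, $\xi_2=\bar D\kappa$, and
$$
\Pi_i=\Span\{D^j\xi_a:\ j\leq i,\ a=1,2\},\qquad\Pi_{-1}=0,\qquad\Pi=\bigcup_i\Pi_i.
$$

\begin{lemma}\label{l_can}
Let $y$ be a polynomial surface of isotropy order $k\leq\infty$.
\begin{enumerate}
\item $\ip{D^i\xi_a}{D^j\xi_b}=0$ whenever $i+j<2k$.
\item $\bar DD^i\xi_a-D^i\bar D\xi_a\in\Pi_{i-1}$ whenever $i\leq k$.
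\item If $k<\infty$, then $h_{ab}=\ip{D^k\xi_a}{D^k\xi_b}$ has rank one and $h_{11}\neq0$. The function $\mu_0$ defined by $\bar\mu_0=-2h_{12}/h_{11}$ satisfies $\theta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{structure}, Lemma \ref{l_return} applies to $B=V$ with
$$
u_1=Y,\quad u_2=Y_{\bar z},\quad c=2\varepsilon,\quad M_0=\tfrac12\varepsilon,\quad\text{where}\quad\varepsilon=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
Let $l$ be the number it provides, with $l=\infty$ if all the products vanish. We prove the three statements with $l$ in place of $k$, and then that $l=k$.

The first one is part of Lemma \ref{l_return}. For $i<l$ we have $\ip{D^i\xi_a}\kappa=0$, so $[\bar D,D]D^i\xi_a$ is a multiple of $\kappa$, by \eqref{Ricci}. The second statement follows by induction on $i$.

Let $l<\infty$. Since $\Pi_{l-1}\perp\Pi_l$, the second statement and \eqref{Willmore} give
$$
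\bar\partial h_{11}=2h_{12},\qquad\bar\partial h_{12}=h_{22}-\tfrac{\bar s}2h_{11}.
$$
If $h_{11}$ were zero, $h$ would be zero. Thus $h_{11}\neq0$ and $h_{22}=h_{12}^2/h_{11}$, and then
$$
\bar\partial\bar\mu_0=\bar s-\frac{2h_{22}}{h_{11}}+\frac{4h_{12}^2}{h_{11}^2}=\bar s+\tfrac12\bar\mu_0^2.
$$

Finally, by \eqref{structure}, $\psi_z=D\psi$ for $\psi\in\Pi_{l-1}$. Hence
$$
\partial^{i+2}Y-D^i\kappa\in\Span\{Y,Y_z\}+\Pi_{i-1},\qquad i\leq l,
$$
and $\ip{\partial^{i+2}Y}{\partial^{i+2}Y}=\ip{D^i\kappa}{D^i\kappa}$. This is zero for $i<l$ and equals $h_{11}\neq0$ for $i=l$. So $k=l$.
\end{proof}

\section{A classification theorem}\label{s4}

We treat the two cases $k(y)=\infty$ and $k(y)<\infty$ separately.

\subsection{$y$ is totally isotropic}
In this case a parallel subbundle reduces the codimension.

\begin{proposition}\label{p_iso}
A totally isotropic polynomial surface lies in a round subsphere of even dimension, where it is the twistor projection of a rational curve of rank two. Conversely, the twistor projection of a rational curve of rank two is constant or is a totally isotropic Willmore surface.
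\end{proposition}

\begin{proof}
By Lemma \ref{l_can} and \eqref{Willmore}, the space $\Pi$ is isotropic and stable under $D$ and $\bar D$. As $V^\perp$ is positive definite, $\Pi\cap\bar\Pi=0$. By \eqref{structure}, the real space $(V\oplus\Pi\oplus\bar\Pi)^\perp$ is stable under $\partial$ and $\bar\partial$, so it is constant. Passing to its orthogonal complement, we may assume that $V^\perp=\Pi\oplus\bar\Pi$ and $n=2+2\dim\Pi$.

Then $W=\Span\{Y,Y_{\bar z}\}\oplus\bar\Pi$ is maximal isotropic and $W\cap\bar W=y$. Equations \eqref{structure} and their conjugates give $\bar\partial W\subset W$ and $\partial\bar\Pi\subset W$. So $W$ is a rational curve, by Lemma \ref{l_field}, and $\bar\Pi$ lies in the kernel of $\omega$. Since $\omega(Y,Y_{\bar z})=1/2$, the rank is two.

Conversely, let $W$ have rank two and let $y=W\cap\bar W$ be non-constant. All the vectors $\partial^jY$ lie in $\bar W$, so $y$ is conformal and totally isotropic. Since $\omega(Y,Y_{\bar z})\neq0$, we have $W=\Span\{Y,Y_{\bar z}\}\oplus U$, where $U=\ker\omega$. For $u\in U$,
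$$
\ip{Y_z}u=\omega(Y,u)=0\quad\text{and}\quad\ip{Y_{z\bar z}}u=\omega(Y_{\bar z},u)=0,
$$
so $U=W\cap V^\perp$. Moreover, $u_z\in W^\perp=W$, hence $Du\in U$. As $\bar\kappa=Y_{\bar z\bar z}+\frac{\bar s}2Y$ belongs to $U$, so does $DD\bar\kappa+\frac s2\bar\kappa$. This vector is real, by the Codazzi equation, and isotropic. Therefore it vanishes.
\end{proof}

\subsection{$y$ is not totally isotropic}
The duality in the next lemma is due to Ma \cite{M}, and the use of the pair $E$ goes back to F.~H\'elein \cite{H}. We give the proof because we need the gauge transformation.

\begin{lemma}\label{l_gauge}
Let $y$ be a surface, let $\hat y\subset V$ satisfy $\theta=0$, and let $E=y\oplus\hat y$. Define $\Gamma$ by $\Gamma p=\lambda p$, $\Gamma\bar p=\lambda^{-1}\bar p$, and $\Gamma=\mathrm{Id}$ on $E\oplus V^\perp$. Then
\begin{equation}\label{gauge}
d_V^\lambda\circ\Gamma=\Gamma\circ d_E^\lambda.
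\end{equation}
If $y$ is polynomial and $\hat y$ is a non-constant adjoint transform, then $E$ and $\hat y$ are polynomial, and $y$ is an adjoint transform of $\hat y$.
\end{lemma}

\begin{proof}
By \eqref{pair}, the $dz$-parts of both sides of \eqref{gauge} act as follows:
\begin{gather*}
Y\mapsto-\tfrac\mu2Y+p,\qquad\hat Y\mapsto\tfrac\mu2\hat Y+\rho p+2\lambda^{-1}\eta,\qquad p\mapsto\lambda\tfrac\mu2p+\kappa,\\
\bar p\mapsto\lambda^{-1}\big(-\tfrac\mu2\bar p+\tfrac12(\rho Y+\hat Y)\big),\qquad\psi\mapsto D\psi+2\lambda^{-1}\big(\ip\psi\eta Y-\ip\psi\kappa\bar p\big).
\end{gather*}
The $d\bar z$-parts agree by conjugation, since $\Gamma$ is real for $|\lambda|=1$. This proves \eqref{gauge}.

If $\Phi$ trivializes $d_V^\lambda$, then $\Phi\Gamma$ trivializes $d_E^\lambda$, so $E$ is polynomial. Applying the equation $[\bar\nabla,A]=0$ for $B=E$ to $\hat Y$, we get $\bar\nabla\hat p=\frac{\bar\mu}2\hat p$. Therefore
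$$
\hat Y_{z\bar z}\equiv\ip{\hat p}{\bar{\hat p}}\,Y\mod\hat Y,\ \hat Y_z,\ \hat Y_{\bar z}.
$$
If $\hat y$ is a non-constant adjoint transform, it is a surface and $\ip{\hat p}{\bar{\hat p}}\neq0$. So $y$ lies in its mean curvature sphere $\hat V$. Since $\ip{\hat p}p=\ip pp=0$, the line $y$ is an adjoint transform of $\hat y$. Now \eqref{gauge} holds for $\hat y$ too, with a gauge $\hat\Gamma$, and $\Phi\Gamma\hat\Gamma^{-1}$ trivializes $d_{\hat V}^\lambda$.
\end{proof}

\begin{lemma}\label{l_order}
Let $y$ be a polynomial surface of isotropy order $k\leq\infty$, and let $\hat y\subset V$ satisfy $\theta=0$. Then $\ip{\partial^j\hat Y}{\partial^j\hat Y}=0$ for $j\leq k$. If $k<\infty$, then
$$
\ip{\partial^{k+1}\hat Y}{\partial^{k+1}\hat Y}=h_{11}(\bar\mu-\bar\mu_0)^2.
$$
\end{lemma}

\begin{proof}
We have $\psi_z=D\psi$ for $\psi\in\Pi_{k-1}$. By \eqref{pair} and induction,
$$
\partial^j\hat Y-2D^{j-1}\eta\in\Span\{\hat Y,p\}+\Pi_{j-2},\qquad1\leq j\leq k+1.
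$$
The plane $\Span\{\hat Y,p\}\subset V$ is isotropic and $\Pi_{j-2}\perp\Pi_{j-1}$. Thus $\ip{\partial^j\hat Y}{\partial^j\hat Y}=4\ip{D^{j-1}\eta}{D^{j-1}\eta}$. This vanishes for $j\leq k$. For $j=k+1$ it equals $4h_{22}+4\bar\mu h_{12}+\bar\mu^2h_{11}=h_{11}(\bar\mu-\bar\mu_0)^2$.
\end{proof}

In particular, when $k<\infty$, the function $\mu_0$ defines an adjoint transform of $y$. We call it the \emph{canonical transform}.

\begin{lemma}\label{l_differ}
Let $y$ be a polynomial surface with $k(y)<\infty$, and let $\hat y$ be a non-constant adjoint transform. Then $k(\hat y)\neq k(y)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l_gauge}, $E$ is polynomial. For $B=E$ we have $AY=p$ and $A\hat Y=\hat p$. So Lemma \ref{l_return} applies with
$$
(u_1,u_2)=(Y,\hat Y),\quad(\xi_1,\xi_2)=(p,\hat p),\quad c=M_0=-\tau,\quad\text{where}\quad\tau=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Let $l\leq\infty$ and $h$ be as in that lemma, with $l=\infty$ if all the products vanish. For $i<l$ the vectors $\nabla^ip$ and $\nabla^i\hat p$ are orthogonal to $p$ and $\hat p$, so $\partial$ and $\nabla$ agree on them. It follows that, for $j\leq l$,
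$$
\partial^{j+1}Y-\nabla^jp\in\Span\{Y,p,\dots,\nabla^{j-1}p\},
$$
and therefore $\ip{\partial^{j+1}Y}{\partial^{j+1}Y}=\ip{\nabla^jp}{\nabla^jp}$. The same holds for $\hat Y$ and $\hat p$.

Since $k(y)<\infty$, we have $l<\infty$. The matrix $M_0c^Thc=-h\tau$ is nilpotent, so its trace $-2h_{12}$ vanishes. As $h$ has rank one, exactly one of $h_{11}$ and $h_{22}$ is non-zero. Hence one of the two surfaces has isotropy order $l-1$, and the other has order at least $l$.
\end{proof}

\begin{proposition}\label{p_step}
Let $y$ be a polynomial surface of finite isotropy order $k$.
\begin{enumerate}
\item The canonical transform is constant if and only if $y$ is minimal in $\R^n$ after a stereographic projection. Otherwise it is a polynomial surface of isotropy order $k+1$.
\item If $k=0$, there is no other adjoint transform. If $k\geq1$, every solution $\mu\neq\mu_0$ of $\theta=0$ gives an adjoint transform. It is a polynomial surface of isotropy order $k-1$, and its canonical transform is $y$.
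\end{enumerate}
\end{proposition}

\begin{proof}
A constant null line $q\subset V$ has $\hat p=0$, so it is an adjoint transform. By Lemma \ref{l_order} it is the canonical one. This proves the first assertion of (1).

Let the canonical transform $\hat y$ be non-constant. It is polynomial by Lemma \ref{l_gauge}, and $k(\hat y)\geq k$ by Lemma \ref{l_order}. Applying Lemma \ref{l_order} to $\hat y$ and its adjoint transform $y$, we see that $k(\hat y)$ is finite and $k\geq k(\hat y)-1$. Then Lemma \ref{l_differ} gives $k(\hat y)=k+1$.

Now let $\mu\neq\mu_0$. By Lemma \ref{l_order}, $\hat y$ is non-constant, it is conformal exactly when $k\geq1$, and then $k(\hat y)=k-1$. It is polynomial by Lemma \ref{l_gauge}. Its adjoint transform $y$ has larger order, so it must be the canonical one.
\end{proof}

Together, the two cases give the classification.

\begin{theorem}\label{thm_class}
Let $y:\Sp^2\to\Sp^n$ be a Willmore immersion. Then one of the following holds:
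\begin{enumerate}
\item $y$ is totally isotropic, lies in a round subsphere of even dimension, and is the twistor projection of a rational curve of rank two; or
\item $y$ has finite isotropy order $k$, and there is a unique finite sequence of Willmore surfaces $y=y_0,y_1,\dots,y_m$ such that $y_{j+1}$ is an adjoint transform of $y_j$, the isotropy order of $y_j$ is $k+j$, and $y_m$ is, after a stereographic projection, a minimal surface $F+\bar F$ in $\R^n$, with $F$ a rational null curve in $\C^n$. Moreover, $2(k+m)+3\leq n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{p_poly}, $y$ is polynomial. If it is totally isotropic, we apply Proposition \ref{p_iso}.

Otherwise, let $y_{j+1}$ be the canonical transform of $y_j$, as long as this transform is non-constant. By Proposition \ref{p_step}, each $y_j$ is polynomial and has order $k+j$. By \eqref{bound} the process stops at some $y_m$ with $2(k+m)+3\leq n$, and $y_m$ is a minimal surface $x$ in $\R^n$. The sequence is unique, because only the canonical transform raises the order, and it is constant exactly for minimal surfaces.

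Finally, $x\in\F^n$ and $x_{z\bar z}=0$. By Lemma \ref{l_field}, $x_z=F'$ for a rational map $F$, and $x-F-\bar F$ is constant. We absorb the constant into $F$. Since $x$ is conformal, $F$ is a null curve.
\end{proof}

\section{Construction of Willmore spheres}\label{s5}

\subsection{Rational data}
Call a polynomial surface \emph{algebraic} if both $y$ and $\Phi$ can be taken over $\F_0=\C(z,\bar z)$. The plane $I=\Span\{Y,Y_{\bar z}\}\subset V$ is stable under $\bar\nabla$, and \eqref{pair} gives
$$
\bar\nabla\bar p=\tfrac{\bar\mu}2\bar p+\tfrac{\bar\theta}2Y.
$$
The line $y$ is not stable. So the solutions of $\theta=0$ correspond exactly to the $\bar\nabla$-stable lines of $I$.

\begin{lemma}\label{l_basis}
If $y$ is algebraic, then $I$ has a basis $v_1,v_2\in\F_0^{n+2}$ with $\bar\nabla v_a=0$. The $\bar\nabla$-stable lines of $I$ over $\F$ are those spanned by $v_2$ and by $v_1+gv_2$, with $g\in\C(z)$.
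\end{lemma}

\begin{proof}
After multiplication by a power of $\lambda$, the columns of $\Phi^{-1}$ are $n+2$ independent solutions of $(\bar\nabla+\lambda\bar A)w=0$ in $\F_0[\lambda]^{n+2}$. Their values at $\lambda=0$ are killed by $\bar\nabla$. If these values are dependent over $\F_0$, they are dependent over $\C(z)$, as one sees by differentiating a shortest relation. We then replace one of the solutions involved by the corresponding combination divided by $\lambda$. This lowers the order of vanishing of the determinant at $\lambda=0$. After finitely many steps we obtain a basis of $\F_0^{n+2}$ killed by $\bar\nabla$.

In this basis, the reduced echelon basis $v_1,v_2$ of $I$ is killed by $\bar\nabla$, as in Lemma \ref{l_field}. The line spanned by $v_1+gv_2$ is stable if and only if $g_{\bar z}=0$.
\end{proof}

\begin{proposition}\label{p_data}
Let $F$ be a rational null curve such that $y_m=F+\bar F$ has finite isotropy order $k+m$, where $k,m\geq0$. Choose successively non-canonical adjoint transforms $y_{j-1}$ of $y_j$, for $j=m,\dots,1$. At each step the possible choices are parametrized by one arbitrary rational function of $z$. The result $y_0$ is an algebraic Willmore surface of type $(k,m)$, and every Willmore immersion of $\Sp^2$ of type $(k,m)$ arises in this way.
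\end{proposition}

\begin{proof}
Let $x=F+\bar F$ and $E=T_x\Span\{o,q\}$. In the frame $T_x$ the connection $\nabla$ of $E$ is trivial, and $d_E^\lambda$ is trivialized by $T_{x^\lambda}T_x^{-1}$, where $x^\lambda=\lambda^{-1}F+\lambda\bar F$. By \eqref{gauge}, $y_m$ is algebraic.

Suppose that $y_j$ is algebraic. In Lemma \ref{l_basis} we may choose $v_2$ on the line of the canonical transform. By Proposition \ref{p_step}, the other adjoint transforms correspond to the lines spanned by $v_1+gv_2$, with $g\in\C(z)$. They are defined over $\F_0$, and so is their trivialization $\Phi\Gamma\hat\Gamma^{-1}$. The assertions now follow from Proposition \ref{p_step} and Theorem \ref{thm_class}.
\end{proof}

\begin{remark}
The construction uses only differentiation and linear algebra. Together with Proposition \ref{p_iso}, it shows that every Willmore immersion of $\Sp^2$ is given by rational functions of $z$ and $\bar z$. Arbitrary data may produce singular points, and we do not characterize the data that avoid them. We show next that such data exist for every type.
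\end{remark}

\subsection{Immersed examples}
We start from rational normal curves, as Bryant \cite{B2} did for $n=3$.

\begin{lemma}\label{l_minimal}
For every $\ell\geq0$ there is a Willmore immersion $\Sp^2\to\Sp^{2\ell+3}$ of type $(\ell,0)$.
\end{lemma}

\begin{proof}
Let $\delta=2\ell+4$ and $f(z)=(1,z,\dots,z^\delta)$. Give $\C^{\delta+1}$ the non-degenerate symmetric form for which $\ip{f(z)}{f(w)}=(z-w)^\delta$. Then $\ip{f^{(j)}}{f^{(j)}}$ vanishes for $j\leq\ell+1$ and does not vanish for $j=\ell+2$.

Let $q$ be the vector with $\ip fq=-P$, where $P=z^\delta-z$. The dual form pairs $z^i$ only with $z^{\delta-i}$, so $q$ is null. Choose a null vector $o$ with $\ip oq=-1$, and identify $\{o,q\}^\perp$ isometrically with $\C^{2\ell+3}$. Then $f/P=T_Fo$ for a rational map $F$. By \eqref{Euclid}, $F$ is a null curve and $x=F+\bar F$ has isotropy order $\ell$. Since $[f]$ is an immersion of the Riemann sphere, $x$ is an immersion away from the zeros of $P$, including at $\infty$.

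The zeros of $P$ are simple. At such a zero $z_1$, the vector $f(z_1)$ is not a multiple of $q$, because $P$ is not a multiple of $(z-z_1)^\delta$. So $F$ has a simple pole at $z_1$, with residue $a\neq0$, and $\ip FF$ has at most a simple pole. With $w=z-z_1$, the lift $|w|^2T_xo$ is therefore analytic at $w=0$, and
$$
|w|^2T_xo=\big(\ip a{\bar a}+O(|w|)\big)q+a\bar w+\bar aw+O(|w|^2).
$$
As $a$ is null and non-zero, $x$ extends to an analytic immersion at $z_1$. It is Willmore by continuity.
\end{proof}

\begin{lemma}\label{l_generic}
Let $y:\Sp^2\to\Sp^n$ be a Willmore immersion with $1\leq k(y)<\infty$. Then $y$ has a non-canonical adjoint transform that is an immersion of $\Sp^2$.
\end{lemma}

\begin{proof}
Now $(I,\bar\nabla)$ is a holomorphic bundle of rank two on $\Sp^2$. Choose a line bundle $\mathcal L$ of degree so large that the space $H$ of holomorphic sections of $I\otimes\mathcal L$ realizes every holomorphic $1$-jet at every point. Locally a non-zero $v\in H$ has the form $\alpha Y+\beta Y_{\bar z}$. It defines an adjoint transform $\hat y$, with $\bar\mu=2\alpha/\beta$, spanned by
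$$
|\beta|^2N+2\alpha\bar\beta Y_z+2\bar\alpha\beta Y_{\bar z}+2|\alpha|^2Y.
$$
So $\hat y$ is analytic wherever $v\neq0$. At any point, the values $\alpha,\beta,\alpha_z,\beta_z$ can be prescribed freely.

We estimate the real codimension, in $\Sp^2\times H$, of the set of pairs $(z,v)$ such that $\hat y$ fails to be an immersion at $z$. The condition $v(z)=0$ has codimension $4$.

Where $\beta\neq0$, the map $\hat y$ is singular if and only if $\hat p=0$, that is,
$$
\bar D\kappa+\tfrac{\bar\mu}2\kappa=0\quad\text{and}\quad\bar\mu_z=2\ip\kappa{\bar\kappa}.
$$
Since $\kappa\not\equiv0$, the first equation defines a proper real analytic subset of the $(z,\bar\mu)$-space. The second one then fixes $\bar\mu_z$. This condition has codimension at least $3$.

Near a point where $\beta=0$ and $\alpha\neq0$, put $\nu=1/\bar\mu$. The equation $\theta=0$ reads $\nu_{\bar z}=-\frac12-\bar s\nu^2$, and $\hat y$ is spanned by $|\nu|^2N+\bar\nu Y_z+\nu Y_{\bar z}+\frac12Y$. At $\nu=0$ the $z$-derivative of this vector is $\nu_zY_{\bar z}$. So $\hat y$ is singular there only if $\nu=\nu_z=0$, which has codimension $4$.

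Since $\dim\Sp^2=2$, the projection of all these pairs to $H$ has measure zero. The sections that give the canonical transform lie in a proper subspace of $H$. Almost every $v$ thus has the required properties.
\end{proof}

\begin{theorem}\label{thm_exist}
For all integers $k,m\geq0$ with $2(k+m)+3\leq n$ there is a Willmore immersion $\Sp^2\to\Sp^n$ of type $(k,m)$.
\end{theorem}

\begin{proof}
Start with the immersion of type $(k+m,0)$ given by Lemma \ref{l_minimal}, and apply Lemma \ref{l_generic} $m$ times. By Proposition \ref{p_step}, each step turns a Willmore immersion of type $(i,j)$ into one of type $(i-1,j+1)$.
\end{proof}

\subsection{The Willmore energy}
We express the energy as the degree of a vector bundle, as G.~Segal \cite{S} did for harmonic maps into unitary groups.

\begin{theorem}\label{thm_energy}
The Willmore energy of a Willmore immersion $\Sp^2\to\Sp^n$ is an integer multiple of $4\pi$.
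\end{theorem}

\begin{proof}
Take $\Phi$ as in Proposition \ref{p_poly}. Let $\sigma$ be the reflection equal to $1$ on $V$ and to $-1$ on $V^\perp$, and let $\sigma_0=\sigma(z_0)$. Since $d_V^{-\lambda}=\sigma\circ d_V^\lambda\circ\sigma$, we have $\Phi(-\lambda)=\sigma_0\Phi(\lambda)\sigma$.

Let $\mathcal H$ be the space of $u\in\C^{n+2}[\lambda,\lambda^{-1}]$ with $u(-\lambda)=\sigma_0u(\lambda)$. Give it the symmetric form defined by the constant term of $\ip u{u'}$. At each point of $\Sp^2$,
$$
\mathcal H=\Phi\Big(\bigoplus_j\lambda^jV_j\Big),
$$
where $V_j=V$ for even $j$ and $V_j=V^\perp$ for odd $j$. Let $P_0$ be the projection onto the positive powers of $\lambda$, and let $P=\Phi P_0\Phi^{-1}$ act on $\mathcal H$.

Denote by $\mathcal H^{>R}$ and $\mathcal H^{\geq-R}$ the subspaces involving only the indicated powers of $\lambda$. For large $R$, at every point,
$$
\mathcal H^{>R}\subset P\mathcal H\subset\Phi I\oplus P\mathcal H\subset\mathcal H^{\geq-R}.
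$$
Thus $\mathcal E=P\mathcal H/\mathcal H^{>R}$ is a subbundle of the trivial bundle with fibre $\mathcal H^{\geq-R}/\mathcal H^{>R}$, which is finite-dimensional and non-degenerate. Since $I$ is maximal isotropic in $V$, the subbundle $\Phi I\oplus\mathcal E$ is its own orthogonal complement. The determinant of the tautological bundle over the manifold of maximal isotropic subspaces is the square of the pure spinor line bundle. So $\deg I+\deg\mathcal E$ is even. The bundle $y$ is trivial and $I/y$ is isomorphic to the bundle of $(0,1)$-vectors, so $\deg I=-2$. Hence $\deg\mathcal E$ is even.

On the other hand, $\deg\mathcal E=\frac i{2\pi}\int\trace(P\,dP\wedge dP)$. With
$$
\gamma=\Phi^{-1}d\Phi=(\lambda^{-1}-1)A\,dz+(\lambda-1)\bar A\,d\bar z,
$$
we have
$$
\Phi^{-1}(P\,dP\wedge dP)\Phi=-P_0\gamma(1-P_0)\wedge(1-P_0)\gamma P_0.
$$
This operator acts on $\lambda V^\perp$ as $-\bar AA\,d\bar z\wedge dz$, and it kills the other summands $\lambda^jV_j$. By \eqref{structure}, $\bar AA\psi=-2\ip\psi\kappa\bar\kappa$ for $\psi\in V^\perp$. Using the Gauss--Bonnet theorem, we get
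$$
\deg\mathcal E=-\frac1{2\pi}\int_{\Sp^2}2i\ip\kappa{\bar\kappa}\,dz\wedge d\bar z=-\frac{\mathcal W-4\pi}{2\pi}.
$$
Since this number is even, $\mathcal W\in4\pi\mathbb Z$.
\end{proof}

\end{document}
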